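\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Def}{Definition}[section]
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Cor}[Def]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Ocneanu Cells and Boltzmann Weights \\ beyond the $SU(3)$ $\mathcal{ADE}$ Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the determination of Ocneanu cells from the $SU(3)$ $\mathcal{ADE}$ graphs, whose norms are less than $3$, to a series of finite graphs $\mathcal{S}_d$ of arbitrary integer norm $d$. The cell systems on $\mathcal{S}_d$ are exactly the systems of $d^2$ equiangular lines in $\mathbb{C}^d$. Up to equivalence they form finitely many points and circles. Circles are impossible when $d\equiv1,2 \pmod 4$, when $d\equiv7,11\pmod{16}$, and when $d=4$. In these dimensions there are therefore only finitely many maximal systems of equiangular lines, with no symmetry assumed. We also construct cells on graphs with a single vertex.
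\end{abstract}

\section{Introduction}

A cell system in the sense of Ocneanu \cite{Oc} realises Kuperberg's $A_2$ webs \cite{Ku} on the paths of a graph whose Perron-Frobenius eigenvalue is a quantum number $[3]_q$. It produces a representation of the Hecke algebra, and with it the Boltzmann weights of an integrable lattice model. Evans and Pugh \cite{EP} computed cells for all the $SU(3)$ $\mathcal{ADE}$ graphs other than $\mathcal{E}_4^{(12)}$. On each finite graph they found one or two solutions up to equivalence, in some cases under a symmetry assumption. The missing graph was treated by Edie-Michell and Marinelli \cite{EM}. Copeland and Edie-Michell \cite{CE} gave a cell calculus for $SU(N)$, and their paper describes the classification of the associated module categories by Edie-Michell and Gannon.

All these results concern roots of unity, where $[3]_q<3$. The definition in \cite{EP} allows any graph, but for $[3]_q>3$ the only solutions given there are on the infinite graph $\mathcal{A}^{(\infty)}$. We know of no earlier example on a finite graph in that range. Here we study existence and the number of solutions for a series of finite graphs $\mathcal{S}_d$ with $[3]_q=d$. The series begins with the $\mathcal{ADE}$ graphs $\mathcal{S}_1=\mathcal{A}^{(4)}$ and $\mathcal{S}_2=\mathcal{D}^{(6)}$.

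Our first result (Theorem \ref{thm:cells}) is that the cell systems on $\mathcal{S}_d$ are precisely the systems of $d^2$ equiangular lines in $\mathbb{C}^d$, usually called SICs. Zauner \cite{Za} conjectured that these exist for every $d$, see also \cite{RBSC}, and exact solutions have long been known in many dimensions \cite{SG}. Building on the programme of Appleby, Flammia and Kopp \cite{AFK}, Radchenko and Wheeler have given a proof of existence for all $d$ in a preprint following \cite{RW}; we quote this from the account in \cite[\S1]{Va}. Granting their theorem, every positive integer is the Perron-Frobenius eigenvalue of a finite graph which carries cells. None of our theorems depends on it.

Our main result (Theorem \ref{thm:main}) concerns the number of solutions. For every $d$, the equivalence classes of cell systems on $\mathcal{S}_d$ form a finite union of points and circles. Their number is finite if
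\[
d\equiv1,2\pmod 4,\qquad d\equiv7,11\pmod{16},\qquad\text{or}\qquad d=4 .
\]
No symmetry is imposed. For $d=3$ circles do occur \cite{Za,Sz}. The closest earlier result that we know for $d>3$ is that of Bruzda, Goyeneche and \.Zyczkowski \cite{BGZ}, who checked by computer that known SICs in dimensions $4$ to $16$ are isolated. Van Loo and Oggier \cite{VO} showed that if a SIC exists then an algebraic one exists. In the dimensions above we obtain that every SIC is isolated and is algebraic up to equivalence.

One expects finiteness for all $d\neq3$, and we fall short of this. The cases left open are the multiples of $4$ from $8$ onwards, and $d>3$ with $d\equiv3,15\pmod{16}$. There we prove only that any infinite family consists of circles of a very restricted form.

The method of pairing a second order equation with linear relations among the first order ones is familiar from the rigidity theory of frameworks \cite{CW}. The circles are analogues of the affine families of complex Hadamard matrices \cite{TZ}.

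Sections \ref{sec:graphs} and \ref{sec:cells} introduce the graphs and the cell equations. We solve the equations for $\mathcal{S}_d$ in Section \ref{sec:S}, study deformations in Section \ref{sec:def}, and count solutions in Section \ref{sec:count}. Section \ref{sec:R} treats graphs with one vertex.

\section{The graphs $\mathcal{S}_d$ and $\mathcal{R}_d$}\label{sec:graphs}

The graph $\mathcal{S}_d$ has vertices $L$, $R$ and $1,\dots,d^2$. Its edges are
\[
\gamma_\alpha:L\to R\quad(1\le\alpha\le d),\qquad \mu_j:R\to j,\quad \nu_j:j\to L\quad(1\le j\le d^2).
\]
Its Perron-Frobenius eigenvalue is $d$, with weights $\phi_L=\phi_R=d$ and $\phi_j=1$. The graph $\mathcal{S}_3$ is the McKay graph of the Heisenberg group of order $27$ in $SU(3)$. The graph $\mathcal{R}_d$ has one vertex, of weight $1$, and $d$ loops.

From now on $d\ge2$. Write $[m]=(q^m-q^{-m})/(q-q^{-1})$ and choose $q$ with $[2]=\sqrt{d+1}$, so that $[3]=d$. For $d>3$ we may take $q>1$, and then
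\[
q^2=\tfrac12\Big(d-1+\sqrt{(d-3)(d+1)}\Big).
\]
This is a unit of the real quadratic field which appears in the arithmetic of SICs \cite{AFMY}.

\section{Ocneanu Cells}\label{sec:cells}

Let $s(\alpha)$ and $r(\alpha)$ be the source and range of an edge $\alpha$. We write out the equations which are drawn in \cite[Definition 3.1]{EP}.

\begin{Def}[\cite{Oc,EP}]
A \textbf{cell system} assigns a complex number $W(\alpha,\beta,\gamma)$, invariant under cyclic permutation, to each closed path $\alpha\beta\gamma$ of length three, subject to the following equations.

(i) For each type I frame, that is, edges $\alpha,\alpha'$ with the same source and the same range,
\begin{equation}\label{I}
\sum_{\beta,\gamma}W(\alpha,\beta,\gamma)\overline{W(\alpha',\beta,\gamma)}=[2]\,\phi_{s(\alpha)}\phi_{r(\alpha)}\,\delta_{\alpha,\alpha'}.
\end{equation}

(ii) For each type II frame, that is, edges with $s(\alpha_1)=s(\alpha_4)$, $s(\alpha_2)=s(\alpha_3)$, $r(\alpha_1)=r(\alpha_2)$ and $r(\alpha_3)=r(\alpha_4)$,
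\begin{align}
&\sum_{\beta_1,\dots,\beta_4}\phi_{r(\beta_1)}^{-1}\,W(\alpha_1,\beta_1,\beta_4)\overline{W(\alpha_2,\beta_1,\beta_2)}\,W(\alpha_3,\beta_3,\beta_2)\overline{W(\alpha_4,\beta_3,\beta_4)}\nonumber\\
&\qquad=\phi_{s(\alpha_1)}\phi_{r(\alpha_1)}\big(\phi_{r(\alpha_3)}\delta_{\alpha_1,\alpha_2}\delta_{\alpha_3,\alpha_4}+\phi_{s(\alpha_3)}\delta_{\alpha_1,\alpha_4}\delta_{\alpha_2,\alpha_3}\big).\label{II}
\end{align}
\end{Def}

Two cell systems are \emph{equivalent} if they differ by unitary changes of basis in the spaces spanned by the edges from one vertex to another \cite[Definition 4.1]{EP}. The associated representation of the Hecke algebra is
\begin{equation}\label{U}
\mathcal{U}^{\rho_1,\rho_2}_{\rho_3,\rho_4}=\phi_{s(\rho_1)}^{-1}\phi_{r(\rho_2)}^{-1}\sum_\lambda W(\lambda,\rho_3,\rho_4)\overline{W(\lambda,\rho_1,\rho_2)}.
\end{equation}
The weights $q^{2/3}1-q^{-1/3}\mathcal{U}$ satisfy the Yang-Baxter equation by \cite[Lemma 3.2]{EP}. That computation does not need $|q|=1$. For $q>1$ these weights are self-adjoint instead of unitary.

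\section{$\mathcal{S}_d$ graphs}\label{sec:S}

Inner products are conjugate linear in the first variable. A \emph{SIC} is an indexed family $v_1,\dots,v_{d^2}\in\mathbb{C}^d$ whose Gram matrix $G_{jk}=\ip{v_j}{v_k}$ satisfies
\begin{equation}\label{sic}
|G_{jk}|^2=\frac{1+d\,\delta_{jk}}{d+1}.
\end{equation}
Two SICs are \emph{equivalent} if $v_j'=z_jTv_j$ for a unitary $T$ and phases $z_j$. Put $P_j=v_jv_j^*$. The following is standard \cite{Za,RBSC}.

\begin{Lemma}\label{lem:design}
For any SIC, $\sum_jP_j=d\,1$ and $\sum_j\Tr(P_jX)P_j=\frac d{d+1}(X+\Tr(X)1)$ for all $X\in M_d(\mathbb{C})$. In particular
\begin{equation}\label{D}
\sum_j\ip u{v_j}\ip{v_j}w\ip{u'}{v_j}\ip{v_j}{w'}=\frac d{d+1}\big(\ip uw\ip{u'}{w'}+\ip u{w'}\ip{u'}w\big).
\end{equation}
\end{Lemma}
\emph{Proof:}
By (\ref{sic}) the matrix $(\Tr P_jP_k)$ is nonsingular, so the $P_j$ are a basis of $M_d(\mathbb{C})$. Both $\sum_jP_j$ and $d\,1$ have trace $d$ against every $P_k$, which gives the first identity. The second then holds for $X=P_k$, and so for all $X$. Taking $X=w'u'^*$ gives (\ref{D}).
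\hfill$\Box$

\begin{Thm}\label{thm:cells}
The cell systems on $\mathcal{S}_d$ are exactly
\[
W(\gamma_\alpha,\mu_j,\nu_j)=\sqrt{d\,[2]}\;v_j(\alpha),
\]
where $(v_j)$ is a SIC in $\mathbb{C}^d$. Two cell systems are equivalent if and only if the SICs are equivalent.
\end{Thm}
\emph{Proof:}
The triangles of $\mathcal{S}_d$ are the $\gamma_\alpha\mu_j\nu_j$, so any assignment of cells has the stated form for some vectors $v_j$. The type I frames on $\mu_j$ and on $\nu_j$ say that $\|v_j\|=1$. Those on $\gamma_\alpha,\gamma_{\alpha'}$ say that $\sum_jv_jv_j^*=d\,1$.

The four edges of a type II frame are all $\mu$'s, all $\nu$'s or all $\gamma$'s. For the frames $(\mu_j,\mu_j,\mu_k,\mu_k)$ and $(\nu_j,\nu_k,\nu_k,\nu_j)$, equation (\ref{II}) reads
\[
d^{-1}(d\,[2])^2|G_{jk}|^2=d+d^2\delta_{jk},
\]
which is (\ref{sic}). For the remaining frames it reads
\[
(d\,[2])^2\sum_jv_j(\alpha_1)\overline{v_j(\alpha_2)}v_j(\alpha_3)\overline{v_j(\alpha_4)}=d^3(\delta_{\alpha_1,\alpha_2}\delta_{\alpha_3,\alpha_4}+\delta_{\alpha_1,\alpha_4}\delta_{\alpha_2,\alpha_3}),
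\]
which is (\ref{D}). By Lemma \ref{lem:design}, all the equations together are equivalent to (\ref{sic}).

An equivalence of cells consists of a unitary on the span of the $\gamma_\alpha$ and a phase for each $\mu_j$ and $\nu_j$. This is an equivalence of SICs.
\hfill$\Box$

\medskip
The nonzero blocks of the Hecke representation (\ref{U}), labelled by the endpoints of the paths, are
\[
[U^{(L,j)}]_{\alpha,\alpha'}=[U^{(j,R)}]_{\alpha,\alpha'}=[2]\,\overline{v_j(\alpha)}\,v_j(\alpha'),\qquad [U^{(R,L)}]_{j,k}=\frac{[2]}d\,G_{jk}.
\]

For $d=2$ a SIC is a labelled regular tetrahedron in the Bloch sphere, and there are two of these up to rotation. This recovers the two conjugate solutions for $\mathcal{D}^{(6)}$ in \cite{EP}, without the orbifold assumption. The exact SICs in \cite{SG} and its references give cells for $d\le15$ and $d=19,24,35,48$. The existence theorem of Radchenko and Wheeler quoted in the Introduction gives them for all $d$.

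\section{Deformations of the cells for $\mathcal{S}_d$}\label{sec:def}

Throughout this section $v_k=v_k(t)$ is a smooth one-parameter family of SICs, and $\xi_k=\dot v_k$.

\begin{Lemma}\label{lem:gauge}
After a smooth family of equivalences we may assume that, for all $t$,
\begin{equation}\label{gauge}
\xi_k\perp v_k,\qquad\sum_k\xi_kv_k^*=0 .
\end{equation}
\end{Lemma}
\emph{Proof:}
Let $X=\sum_k(1-P_k)\dot v_kv_k^*$. Then $\Tr X=0$ and $X+X^*=\sum_k\dot P_k=0$. For traceless $H$, Lemma \ref{lem:design} gives $\sum_k(1-P_k)HP_k=\frac{d^2}{d+1}H$. Take $H=-\frac{d+1}{d^2}X$ and solve $\dot T=TH$ with $T$ unitary. Replacing $v_k$ by $Tv_k$ replaces $X$ by $T(X+\frac{d^2}{d+1}H)T^*=0$. Multiplying each $v_k$ by a phase leaves $X$ unchanged, and the phase can be chosen so that $\dot v_k\perp v_k$.
\hfill$\Box$

\medskip
We assume (\ref{gauge}) from now on. For $d^2\times d^2$ matrices, $A\circ B$ is the entrywise product, and $\bar A$, $\Re A$, $\Im A$ are taken entrywise. We use the \emph{bilinear} pairing
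\[
(A,B)=\sum_{j,k}A_{jk}B_{jk}=\Tr(A^TB),\qquad \|A\|^2=(A,\bar A).
\]
The identity matrix is $I$ and the all-ones matrix is $J$.

Call a family of vectors $\eta=(\eta_k)$ \emph{admissible} if $\eta_k\perp v_k$ for all $k$. For such a family put
\[
M(\eta)_{jk}=(d+1)\ip{v_j}{\eta_k}G_{kj}.
\]
This matrix has zero diagonal, and $M(\eta)_{jk}G_{jk}=\ip{v_j}{\eta_k}$ for all $j,k$.

\begin{Lemma}\label{lem:mom}
Let $b,b',b'',b'''$ be the matrices of admissible families $\eta,\eta',\eta'',\eta'''$. Then
\begin{itemize}
\item[(a)] $Jb=0$;
\item[(b)] $(b^*b')_{kl}=d(d+1)\ip{\eta_k}{\eta'_l}G_{lk}$;
\item[(c)] $b^Tb'=d\,b^T\circ b'$;
\item[(d)] $(b\circ\bar b)^Tb'=(b^*b')\circ b^T$;
\item[(e)] $\sum_jb_{jk}b'_{jk}\overline{b''_{jk}}=0$;
\item[(f)] $\sum_jb_{jk}b'_{jk}\overline{b''_{jk}b'''_{jk}}=d(d+1)\big(\ip{\eta''_k}{\eta_k}\ip{\eta'''_k}{\eta'_k}+\ip{\eta'''_k}{\eta_k}\ip{\eta''_k}{\eta'_k}\big)$.
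\end{itemize}
\end{Lemma}
\emph{Proof:}
Part (a) follows from $\sum_jP_j=d\,1$. Note that $b_{jk}\overline{b'_{jk}}=(d+1)\ip{\eta'_k}{v_j}\ip{v_j}{\eta_k}$. With this, each of the other left hand sides is $(d+1)^2$ times a sum of the form (\ref{D}). Terms in which a member of an admissible family is paired with its own $v_k$ vanish. This gives (b), (e) and (f). It also shows that the $(k,l)$ entries on the left of (c) and (d) are
\[
d(d+1)\ip{v_l}{\eta_k}\ip{v_k}{\eta'_l}\qquad\text{and}\qquad d(d+1)\ip{\eta_k}{\eta'_l}\ip{v_l}{\eta_k},
\]
which are the entries on the right.
\hfill$\Box$

\medskip
Put $a=M(\xi)=x+iy$, with $x$ and $y$ real matrices.

\begin{Lemma}\label{lem:first}
We have $a^T=-a$ and $\dot G=2i\,y\circ G$.
\end{Lemma}
\emph{Proof:}
We have $\dot G_{jk}=(a_{jk}+\overline{a_{kj}})G_{jk}$. Since $|G_{jk}|$ is constant, the entries of $a+a^T$ are purely imaginary. Now $(a,a)=0$ by the diagonal of (c), and
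\[
(a,a^T)=(d+1)\Tr\Big(\big(\textstyle\sum_k\xi_kv_k^*\big)^2\Big)=0 .
\]
So the squares of the entries of $a+a^T$ add up to zero, and all these entries vanish.
\hfill$\Box$

\medskip
Define
\[
m=a\circ\bar a,\qquad p=a\circ a,\qquad h=\frac1d\,a^*a,\qquad n_k=\|\xi_k\|^2,\qquad\Xi=\frac1d\sum_k\xi_k\xi_k^*.
\]
The matrices $m$ and $p$ are symmetric with zero diagonal, and $h^T=\bar h=\frac1d aa^*$. By (b), $h_{jk}=(d+1)\ip{\xi_j}{\xi_k}G_{kj}$. By (c) and (d), for any $b=M(\eta)$,
\begin{equation}\label{prod}
ab=d\,a\circ b,\qquad a^2=d\,p,\qquad ma=-d\,h\circ a .
\end{equation}
The $k$th column sum of $p$ is $0$, and that of $m$ is $d(d+1)n_k$. The $k$th row sum of $m$ is $d(d+1)\ip{v_k}{\Xi v_k}$, so that
\begin{equation}\label{nk}
\ip{v_k}{\Xi v_k}=n_k .
\end{equation}
By (f),
\[
\Sigma:=(m,m)=(p,\bar p)=2d(d+1)\sum_kn_k^2 .
\]

\begin{Lemma}\label{lem:pair}
We have $(m,h)=0$ and $(p,h)=(m,p)$. For every admissible $\eta$, with $b=M(\eta)$,
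\[
(m,b)=(p,b)=(\bar p,b)=(\bar h,b)=0,\qquad(h,b)=d(d+1)\sum_k\ip{v_k}{\Xi\eta_k}.
\]
\end{Lemma}
\emph{Proof:}
We have $(m,b)=(\bar p,b)=0$ by (e) and its conjugate. By (\ref{prod}),
\begin{align*}
(m,h)&=\tfrac1d\Tr(maa^*)=-\Tr((h\circ a)a^*)=-(m,h),\\
(m,p)&=\tfrac1d\Tr(ma^2)=-\Tr((h\circ a)a)=(p,h),\\
(p,b)&=\tfrac1d\Tr(a^2b)=\Tr(a(a\circ b))=-(p,b),\\
(\bar h,b)&=\tfrac1d\Tr(a^*ab)=\Tr(a^*(a\circ b))=(m,b).
\end{align*}
Finally (b) gives $(h,b)=\frac1d\Tr(aa^*b)=(d+1)\sum_{k,l}\ip{v_l}{\xi_k}\ip{\xi_k}{\eta_l}$.
\hfill$\Box$

\medskip
We now pass to second order. Fix $t$ and expand
\[
u_k(\tau)=\frac{v_k(t+\tau)}{\ip{v_k(t)}{v_k(t+\tau)}}=v_k+\tau\xi_k+\tau^2\eta_k+O(\tau^3).
\]
The family $\eta$ is admissible; let $b=M(\eta)$. For $j\ne k$ we have $\|u_k\|^2=1+\tau^2n_k+O(\tau^3)$ and
\[
\frac{\ip{u_j}{u_k}}{G_{jk}}=1+\tau(a_{jk}-\overline{a_{jk}})+\tau^2(b_{jk}+\overline{b_{kj}}+h_{jk})+O(\tau^3).
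\]
The squared modulus of the left hand side is $\|u_j\|^2\|u_k\|^2$. Comparing coefficients of $\tau^2$ gives
\begin{equation}\label{second}
Q+B=0,\qquad Q=2m-p-\bar p+h+\bar h-N,\qquad B=2\Re(b+b^T),
\end{equation}
where $N_{jk}=n_j+n_k+2dn_k\delta_{jk}$. This also holds on the diagonal, since $h_{kk}=(d+1)n_k$.

\begin{Lemma}\label{lem:real}
The matrix $p$ is real. Consequently $x\circ y=0$ and $xy+yx=0$.
\end{Lemma}
\emph{Proof:}
By Lemma \ref{lem:pair}, $(m,B)=(p,B)=0$. The column sums give $(m,N)=\Sigma$ and $(p,N)=0$. Pairing (\ref{second}) with $m$ and with $p$, and using Lemma \ref{lem:pair} again, we obtain
\[
2\Sigma-2\Re(m,p)-\Sigma=0,\qquad4(m,p)-(p,p)-\Sigma=0 .
\]
Hence $\Re(p,p)=\Sigma=(p,\bar p)$, so that $\|p-\bar p\|^2=0$. Now take imaginary parts in $p=a\circ a$ and in $dp=a^2$.
\hfill$\Box$

\medskip
The next two lemmas show that all the lines move at the same speed. By (\ref{nk}) the family $\zeta_k=(\Xi-n_k)v_k$ is admissible. Put
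\[
c=M(\zeta),\qquad g_{jk}=\frac{\ip{v_j}{\Xi v_k}}{G_{jk}}=c_{jk}+n_k .
\]
The matrix $g$ is Hermitian, so $\Im c=\Im g$ is skew-symmetric.

\begin{Lemma}\label{lem:supp}
The family $(\Xi\xi_k)$ is admissible, and its matrix $a'$ is skew-symmetric. Moreover
\[
\tfrac2d\,yx=\Im h=-\Im c,\qquad a\circ\Im g=0 .
\]
\end{Lemma}
\emph{Proof:}
Let $Z=d(d+1)\sum_k\|\zeta_k\|^2=d(d+1)\big(d\Tr\Xi^2-\sum_kn_k^2\big)$. By (\ref{sic}) and (\ref{prod}),
\[
(h,\bar h)=(d+1)\Big(d^2\Tr\Xi^2+d\sum_kn_k^2\Big),\qquad(h,h)=d^{-2}\|a^2\|^2=\Sigma .
\]
So $(h,\bar h)-(h,h)=Z$. By Lemmas \ref{lem:mom} and \ref{lem:pair}, $(c,\bar c)=(h,c)=Z$ and $(c,c)=(\bar h,c)=0$. Therefore
\[
\|\Im h\|^2=\|\Im c\|^2=-(\Im h,\Im c)=Z/2,
\]
and $\Im h=-\Im c$. Also $d\Im h=yx-xy=2yx$ by Lemma \ref{lem:real}.

Since $yx$ anticommutes with $x$ and with $y$, the skew-symmetric matrices $a$ and $\Im c$ anticommute. Their product is therefore skew-symmetric. Write $a'_{lk}=(d+1)\ip{v_l}{\Xi\xi_k}G_{kl}$. We have $ac=d\,a\circ c$, and $a\bar c=-\overline{a^*c}$ is given by (b). Thus
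\[
\tfrac1d\big(a(c-\bar c)\big)_{kl}=a_{kl}c_{kl}+(d+1)\ip{\zeta_l}{\xi_k}G_{kl}=a_{kl}g_{kl}+a'_{lk}.
\]
The diagonal of this matrix vanishes, so $\ip{v_k}{\Xi\xi_k}=0$. Its symmetric part vanishes, so
\[
a\circ(c-\bar c)+a'+a'^T=0 .
\]
Pair this equation with $\overline{a'}$. The first term contributes zero by (e) and its conjugate, and the others contribute $\frac12\|a'+a'^T\|^2$. Hence $a'+a'^T=0$ and $a\circ\Im c=0$.
\hfill$\Box$

\begin{Lemma}\label{lem:scalar}
The operator $\Xi$ is scalar for every $t$.
\end{Lemma}
\emph{Proof:}
Suppose that $a_{jk}\neq0$ at a given time. Then $a_{jk}\ne0$ at nearby times, so $g_{jk}$ is real at all these times by Lemma \ref{lem:supp}. Thus $\Im\dot g_{jk}=0$. Differentiating the definition of $g$ gives
\[
\dot g_{jk}=\frac{\ip{v_j}{\dot\Xi v_k}}{G_{jk}}+a'_{jk}+\overline{a'_{kj}}-2iy_{jk}g_{jk}.
\]
Let $e$ be the matrix of the admissible family $(1-P_k)\dot\Xi v_k+2\Xi\xi_k$. Since $\ip{v_k}{\dot\Xi v_k}$ is real and $a'$ is skew-symmetric, we obtain
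\[
\Im e_{jk}=2y_{jk}(c_{jk}+n_k)\qquad\text{whenever }a_{jk}\ne0 .
\]
Multiply by $\overline{a_{jk}}c_{jk}=\overline{a_{jk}c_{jk}}$ and sum over $j$. By (e) and its conjugate,
\[
\sum_j\overline{a_{jk}c_{jk}}\,e_{jk}=0,\qquad\sum_j\overline{a_{jk}}\,c_{jk}\,\overline{e_{jk}}=0,
\]
so the left hand side gives zero. Since $2iy=a-\bar a$, the term containing $n_k$ gives zero for the same reason. What remains is
\[
0=\sum_j|a_{jk}|^2|c_{jk}|^2-\sum_j\overline{a_{jk}}^{\,2}c_{jk}^2=d(d+1)\,n_k\|\zeta_k\|^2 .
\]
Here we have used (f), and the equality $\ip{\xi_k}{\zeta_k}=0$ from Lemma \ref{lem:supp}.

If $n_k=0$, then $\Xi v_k=0$ by (\ref{nk}), because $\Xi\ge0$. So $\zeta_k=0$ for all $k$, and every $v_k$ is an eigenvector of $\Xi$. These vectors span $\mathbb{C}^d$ and no two are orthogonal, so $\Xi$ is scalar.
\hfill$\Box$

\medskip
Fix a time at which $\dot G\ne0$, and rescale $t$ so that $\Xi=1$ at that time. Put $E=y\circ y$. Let $\mathbf{1}$ be the all-ones vector and $\mathcal{K}=\ker x\cap\mathbf{1}^\perp$.

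\begin{Prop}\label{prop:structure}
The entries of $y$ lie in $\{0,1,-1\}$. We have $xy=yx=0$, $x\mathbf{1}=y\mathbf{1}=0$ and
\begin{equation}\label{E}
2E=J+dI+\tfrac1d(x^2+y^2).
\end{equation}
The matrix $-x^2/d^2$ is the orthogonal projection onto the range of $x$, and its diagonal entries all equal $(d+1)/2d$.
\end{Prop}
\emph{Proof:}
We have $n_k=1$ and $\zeta=0$. By Lemmas \ref{lem:real} and \ref{lem:supp}, $h$ is real and $xy=yx=0$. The equalities $x\mathbf{1}=y\mathbf{1}=0$ follow from (a).

In (\ref{second}) we now have $N=2J+2dI$ and $(h,b)=(N,b)=0$. So $(Q,B)=0$ by Lemma \ref{lem:pair}. Since $Q=-B$ is real, $Q=0$. As $m-p=2E$, this says that
\[
h=J+dI-2E .
\]
Since $dh=-x^2-y^2$, we obtain (\ref{E}). Since $dp=x^2-y^2$, we also obtain
\begin{equation}\label{m}
m=J+dI+\tfrac2d\,x^2 .
\end{equation}
Substitute these expressions for $h$ and $m$ in $ma=-d\,h\circ a$. Using $E\circ x=0$, we find
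\[
dx+\tfrac2d\,x^3+idy=-dx-idy+2id\,y\circ E .
\]
The imaginary part is $y_{jk}^3=y_{jk}$. The real part is $x^3=-d^2x$, so $-x^2/d^2$ is the range projection of $x$. Its diagonal is read off from (\ref{m}).
\hfill$\Box$

\section{The number of cell systems on $\mathcal{S}_d$}\label{sec:count}

We first find the dimensions in which matrices as in Proposition \ref{prop:structure} can exist.

\begin{Lemma}\label{lem:arith}
If matrices $x,y$ as in Proposition \ref{prop:structure} exist, then either $4\mid d$ and $d\ge8$, or $d\equiv3,15\pmod{16}$.
\end{Lemma}
\emph{Proof:}
The rank of $x$ is $\kappa=d(d+1)/2$. A real skew-symmetric matrix has even rank, so $d\equiv0,3\pmod4$.

The matrix $E$ is the adjacency matrix of a simple graph. By (\ref{E}), this graph is regular of degree $\kappa$, and $E$ vanishes on the range of $x$. The space $\mathcal{K}$ has dimension $(d+1)(d-2)/2$ and is invariant under $y$. It is defined over $\mathbb{Q}$, because $x^2$ has integer entries by (\ref{E}). On an eigenvector of $y$ in $\mathcal{K}$ with eigenvalue $id\sigma$, the matrix $E$ acts by $\epsilon=\frac d2(1-\sigma^2)$. From $\Tr E=0$ and $\Tr E^2=d^2\kappa$ we get
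\begin{equation}\label{traces}
\sum\epsilon=-\frac{d(d+1)}2,\qquad\sum\epsilon^2=\frac{d^2(d^2-1)}4,
\end{equation}
where the sums run over an eigenbasis of $\mathcal{K}$.

Suppose that $d=4\ell+3$. The integer matrix $\frac12(E+y)$ has the eigenvalue $\frac d4(1+i\sigma)^2$. Its modulus
\[
\lambda=\tfrac d4(1+\sigma^2)=\tfrac12(d-\epsilon)
\]
is therefore an algebraic integer. In particular $\sigma\ne0$, so the $\sigma$ occur in pairs $\pm\sigma$. Take one $\lambda$ for each pair. The characteristic polynomial of $y$ on $\mathcal{K}$ is even and has rational coefficients. So these $\lambda$ are the roots of a monic rational polynomial, which must have integer coefficients. It follows that $\sum\lambda^2\equiv\sum\lambda\pmod2$. By (\ref{traces}),
\begin{align*}
\sum\lambda&=\frac{d(d^2-1)}8=d(\ell+1)(2\ell+1),\\
\sum\lambda^2&=\frac{d^2(d+1)(3d-1)}{32}=\frac{d^2(\ell+1)(3\ell+2)}2 .
\end{align*}
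The difference is congruent to $3\ell(\ell+1)/2$ modulo $2$. Hence $\ell\equiv0,3\pmod4$, that is, $d\equiv3,15\pmod{16}$.

Suppose that $d=4$. Then $\dim\mathcal{K}=5$, so the eigenvalues of $E$ on $\mathcal{K}$ are $2,\epsilon_1,\epsilon_1,\epsilon_2,\epsilon_2$. By (\ref{traces}), $\epsilon_1+\epsilon_2=-6$ and $\epsilon_1\epsilon_2=4$. Thus $(E-2)(E^2+6E+4)=0$ on $\mathcal{K}$. Checking on $\mathcal{K}$, on the range of $x$ and on $\mathbf{1}$, we find
\[
E^3+4E^2-8E=8\Pi+\tfrac{1320}{16}J,
\]
where $\Pi$ is the projection onto $\mathcal{K}$. We have $\Pi_{kk}=1-\frac1{16}-\frac58=\frac5{16}$ and $(E^2)_{kk}=10$, so $(E^3)_{kk}=45$. This is impossible, since $(E^3)_{kk}$ is twice the number of triangles through the vertex $k$.
\hfill$\Box$

\medskip
Each equivalence class of SICs has exactly one Gram matrix with $G_{1k}>0$ for all $k$, and this matrix determines the class. Let $\mathcal{M}_d$ be the set of these matrices. By Theorem \ref{thm:cells} it parametrises the cell systems on $\mathcal{S}_d$ up to equivalence.

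\begin{Thm}\label{thm:main}
\begin{itemize}
\item[(i)] For every $d\ge2$, the set $\mathcal{M}_d$ is a finite union of points and circles. Up to equivalence, each circle consists of the matrices $(G_{jk}z^{y_{jk}})_{j,k}$ with $|z|=1$, where $y$ is a skew-symmetric matrix with entries in $\{0,1,-1\}$ as in Proposition \ref{prop:structure}.
\item[(ii)] If $d\equiv1,2\pmod4$, or $d\equiv7,11\pmod{16}$, or $d=4$, then $\mathcal{S}_d$ has only finitely many cell systems up to equivalence.
\end{itemize}
\end{Thm}
\emph{Proof:}
The Hermitian matrices with diagonal $1$, positive first row and moduli (\ref{sic}) form a torus, whose coordinates are the remaining phases. The set $\mathcal{M}_d$ is cut out in this torus by $G^2=dG$. Indeed, this equation is necessary by Lemma \ref{lem:design}, and it makes $G/d$ a projection of rank $d$. So $\mathcal{M}_d$ is a real algebraic set. It is therefore a finite union of connected smooth submanifolds \cite[Chapter 2]{BCR}.

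Let $G(t)$ be a smooth path in one of these submanifolds. A smooth orthonormal basis of the range of $G(t)$ realises it by a smooth family of SICs, to which we apply Lemma \ref{lem:gauge}. The normalised Gram matrix has phases $\arg(G_{1j}G_{jk}G_{k1})$. By Lemma \ref{lem:first} and Proposition \ref{prop:structure}, their velocity, when nonzero, is a multiple of
\[
\tilde y_{jk}=y_{1j}+y_{jk}+y_{k1},
\]
for a matrix $y$ as in that proposition. There are only finitely many such $y$. So every tangent vector lies in a fixed finite union of lines in the Lie algebra of the torus.

Each of the submanifolds therefore has dimension at most one. One of dimension one has constant tangent direction, so it is an arc of a circle $(G_{jk}z^{\tilde y_{jk}})$. On this circle $G^2=dG$ is an identity between Laurent polynomials in $z$. It holds on an arc, so it holds on the whole circle. Replacing $\tilde y$ by $y$ changes each matrix by an equivalence. This proves (i), and (ii) follows from Lemma \ref{lem:arith}.
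\hfill$\Box$

\begin{Cor}
For $d$ as in Theorem \ref{thm:main}(ii), there are only finitely many systems of $d^2$ equiangular lines in $\mathbb{C}^d$ up to unitary equivalence. Every such system, and every cell system on $\mathcal{S}_d$, is equivalent to one whose coordinates are algebraic numbers.
\end{Cor}
\emph{Proof:}
The set $\mathcal{M}_d$ is finite and is defined over the real algebraic numbers, so its points are algebraic. The Gram-Schmidt process recovers vectors with algebraic coordinates from $G$.
\hfill$\Box$

\medskip
For $d=3$, the vectors obtained from $(0,1,-z)/\sqrt2$ by the Heisenberg group form a SIC whenever $|z|=1$ \cite{Za,RBSC}. So the circles in Theorem \ref{thm:main}(i) can occur. We do not know whether they occur for any other $d$.

\section{$\mathcal{R}_d$ graphs}\label{sec:R}

A \emph{fiducial vector} is a unit vector $f:\mathbb{Z}_d\to\mathbb{C}$ whose orbit under the Weyl-Heisenberg group is a SIC. This means that
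\begin{equation}\label{fid}
\Big|\sum_{s}f(s)\overline{f(s+t)}\,e^{2\pi ims/d}\Big|^2=\frac1{d+1}\qquad\text{for }(t,m)\in\mathbb{Z}_d^2\setminus\{(0,0)\}.
\end{equation}
The SICs quoted in Section \ref{sec:S} can all be taken to be of this kind.

Suppose that every prime factor of $d$ is congruent to $1$ modulo $3$. Then there is $\omega\in\mathbb{Z}_d$ with $1+\omega+\omega^2=0$. Since $(1-\omega)(1-\omega^2)=3$, both factors are units. We label the loops of $\mathcal{R}_d$ by $\mathbb{Z}_d$.

\begin{Thm}
For such $d$, every fiducial vector $f$ gives a cell system on $\mathcal{R}_d$ by
\[
W(s+u,\;s+\omega u,\;s+\omega^2u)=\sqrt{[2]}\,f(s),\qquad s,u\in\mathbb{Z}_d,
\]
with all other cells zero.
\end{Thm}
\emph{Proof:}
Any two of the three arguments determine $(s,u)$, so $W$ is well defined. A cyclic permutation replaces $u$ by $\omega u$, so $W$ is cyclically invariant. The left hand side of (\ref{I}) is $\delta_{\alpha,\alpha'}[2]\sum_s|f(s)|^2$, as required.

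Define
\[
F_{(\alpha,\alpha'),(\beta,\beta')}=\sum_\gamma W(\alpha,\gamma,\beta)\overline{W(\alpha',\gamma,\beta')}.
\]
Equation (\ref{II}) says that $FF^*=I+ww^*$, where $w_{(\alpha,\alpha')}=\delta_{\alpha,\alpha'}$. An entry of $F$ vanishes unless $\alpha'-\alpha=(1-\omega^2)t$ and $\beta'-\beta=(1-\omega)t$ for some $t$. In that case it equals $[2]f(s)\overline{f(s+t)}$, where $\beta=\omega^2\alpha+(1-\omega^2)s$.

So $F$ splits into $d$ blocks, indexed by $t$, and each block is circulant after a permutation of its columns. The eigenvalues of $FF^*$ are thus $[2]^2$ times the left hand side of (\ref{fid}). They all equal $1$, except for $t=m=0$. There the eigenvalue is $d+1$ and the eigenvector is $w$. As $\|w\|^2=d$, this gives $FF^*=I+ww^*$.
\hfill$\Box$

\medskip
The Hecke representation (\ref{U}) now acts on $\mathbb{C}^d\otimes\mathbb{C}^d$, so these cells give a vertex model. The first case is $d=7$, where $q=1+\sqrt2$.

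We end with a remark on quantum groups. Through the presentation in \cite{Ku}, a cell system on $\mathcal{R}_d$ defines a unitary fibre functor on the representation category of $SU_q(3)$. The fundamental object is sent to a space whose dimension is its quantum dimension $d$. By \cite{BDV} this gives a compact quantum group of Kac type which is monoidally equivalent to $SU_q(3)$, and by \cite{Ar} its dual has property (T). Discrete quantum groups with property (T) were constructed from triangle presentations by Vaes and Valvekens \cite{VV}.

\end{document}
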